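# Silhouettes and exceptional eigenvalues of subgroups of the modular group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the proportion of index $N$ subgroups of the modular group which satisfy Selberg's bound $\lambda_1\ge\frac14$ tends to 0. More precisely, for every $c<3/\pi$, almost all of them have at least $N^{1/17}$ non-zero Laplace eigenvalues below $\frac14-cN^{-1/2}$.

The proof uses the silhouette of Bassino, Nicaud and Weil. We construct test functions on the silhouette, and we show that putting the cone points back lowers their energy.

## 1 Introduction

A finite index subgroup $H$ of $\mathsf G=\mathrm{PSL}_2(\mathbb Z)$ can be seen as a finite graph, and also as a hyperbolic orbifold $X_H=H\backslash\mathbb H$. This paper uses the graph to answer a question on the spectrum of the orbifold.

An eigenvalue of the Laplacian on $X_H$ is *exceptional* if it lies in $(0,\frac14)$, and $H$ has the *Selberg property* if there is none. Selberg [18] conjectured that congruence subgroups have this property, and showed that some other subgroups do not. Does a positive proportion of all subgroups have it? The answer is no.

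**Theorem 1.1.** *Let $0\le c<3/\pi$ and let $H$ be a uniformly random subgroup of index $N$ of $\mathsf G$. With probability tending to 1, $X_H$ has at least $N^{1/17}$ eigenvalues, counted with multiplicity, in the interval $\left(0,\frac14-cN^{-1/2}\right)$. In particular, the Selberg property is negligible.*

The analogy with graphs suggests the opposite answer. Huang, McKenzie and Yau [12] proved that a positive proportion of regular graphs are Ramanujan. Monk [16, Questions 1.3 and 1.4] asks for the same result for Weil–Petersson random surfaces, and for the scale at which the bound $\lambda_1\ge\frac14-\epsilon$ stops being typical. We treat the version of these questions for subgroups of $\mathsf G$, and claim nothing about the Weil–Petersson model.

Earlier results leave the sign of $\lambda_1-\frac14$ undecided. Zograf's criterion [20] for an exceptional eigenvalue requires area at least $32\pi(g+1)$ in genus $g$, whereas a typical $X_H$ has area close to $4\pi g$. Lower bounds $\frac14-o(1)$ were obtained for the new eigenvalues of random covers of cusped surfaces by Hide and Magee [11], and for Brooks–Makover surfaces [7] by Shen and Wu [19]. For covers of closed surfaces, Hide, Macera and Thomas [10] and Kim and Tao [14] locate the edge of the new spectrum up to a small negative power of the degree. For the distribution considered here, Barbieri and Jezernik [1] proved strong convergence. To our knowledge, it was not known that even a positive proportion of subgroups have an exceptional eigenvalue.

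Our starting point is the *silhouette* of Bassino, Nicaud and Weil [3, 4]. It removes the cone points of $X_H$, and it preserves uniformity [4, Theorem 4.1]. Thus $X_H$ is a random surface without cone points, into which about $\sqrt N$ cone points of order 2 are inserted at random places. We show that each insertion lowers the Rayleigh quotient of suitable test functions by about $1/\mathrm{area}(X_H)=3/(\pi N)$ on average.

To profit from this, we need test functions on a size $n$ silhouette whose Rayleigh quotient is at most $\frac14+\epsilon n^{-1/2}$. Functions supported in embedded balls only give $\frac14+O(\log^{-2}n)$. Ours (Proposition 3.3) are sums over walks of hyperbolic length about $n^{1/4}$. Several tools are borrowed: restricting to self-avoiding walks, as in Massoulié [15]; centering the edges of a random matching, as in Bordenave [6]; and sorting walks by the shape of their union, as in Friedman [9] and Feldheim and Sodin [8]. The cusps create a new difficulty. Our walks must follow horocycles for about $\sqrt n$ steps, and so they cannot be self-avoiding in the usual sense.

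**Organization of the paper.** Section 2 recalls the graph, the surface and the silhouette of a subgroup. The test functions are built in Section 3, and Theorem 1.1 is proved in Section 4. Both sections rely on a moment estimate, Proposition 3.1, whose combinatorial proof is postponed to Section 5.

We expect that the constant $3/\pi$ is optimal and that the number of exceptional eigenvalues has order $N^{1/4}$. Neither statement is proved here.

## 2 Preliminaries

Let $T$ be the Farey triangle with vertices $0,\frac12,1$, and let $e$ be its side $(0,1)$. Then $\mathsf G=\langle a,b\mid a^2=b^3=1\rangle$, where $a$ is the half-turn reversing $e$ and $b$ is a rotation of $T$. The *height* of $z=x+iy$ is $h(z)=\max_{g\in\mathsf G}\mathrm{Im}(gz)\ge\sqrt3/2$. We have $|\nabla h|\le h$, and the part of $T$ at height in $dh$ has area at most $3\,dh/h^2$.

All functions are real. Gradients and integrals are hyperbolic, $\Delta\ge0$, and
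$$\mathcal E(u,v)=\int\nabla u\cdot\nabla v-\tfrac14uv,\qquad\mathcal E(u)=\mathcal E(u,u).$$
The essential spectrum of $X_H$ is $[\frac14,\infty)$ [13], so eigenvalues below $\frac14$ are given by the min-max principle. On $\mathbb H$, for compactly supported $\Phi$,
$$\mathcal E(y^{1/2}\Phi)=\int y\,|\nabla\Phi|^2.\tag{1}$$

For $\xi\in\partial\mathbb H$, let $v_\xi$ be the square root of the Poisson kernel with pole $\xi$, normalized to be 1 at a base point. Then $\Delta v_\xi=\frac14v_\xi$ and $|\nabla v_\xi|=\frac12v_\xi$. Let $d\xi$ be the visual probability measure from the base point. If $q$ is a quadratic form, the measure $q(v_\xi)\,d\xi$ does not depend on the base point.

The Stallings graph of a finite index subgroup $H$ records the right action of $a$ and $b$ on its cosets. We view the cosets as *half-edges*, paired by $a$. The orbits of $b$ of size 3 are trivalent vertices, called *triangles*. A *corner* is a set of two half-edges of a triangle. Each of the $\ell_3$ fixed points of $b$ is a leaf, and we attach a leaf to each of the $\ell_2$ fixed points of $a$.

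The orbifold $X_H$ is obtained by gluing copies of $T$ along this graph. A fixed point of $a$ is a side folded on itself, and a fixed point of $b$ is a copy of $\langle b\rangle\backslash T$. Each half-edge $i$ defines a covering $\iota_i:\mathbb H\to X_H$ sending $(T,e)$ to the triangle and side of $i$, with $\iota_{ig}=\iota_i\circ g$. We write $u^i=u\circ\iota_i$.

A *silhouette graph* of size $n$ is a connected graph of this kind on the half-edges $[n]$, without leaves. We use two known facts.

- For a uniform subgroup of index $N$, we have $\ell_2\sim N^{1/2}$ and $\ell_3\sim N^{1/3}$ in probability [2, 17].
- If $b$ is given on $[n]$ without fixed points and $a$ is a uniform perfect matching, the graph is connected with probability tending to 1. The expected number of cycles of any fixed length is bounded [5].

An *insertion* at a half-edge $i$ subdivides the edge of $i$ by a new triangle, and attaches a leaf to that triangle, on the left as seen from $i$. It undoes the moves of [4] which remove one loop. We need the following form of their uniformity theorem.

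**Lemma 2.1.** *Condition on $\ell_2$ and $\ell_3$, with $n=N-3\ell_2-4\ell_3>0$. Up to isomorphism, the graph of $H$ is distributed as follows. Take a uniform silhouette graph of size $n$, and make $\ell_2+\ell_3$ successive insertions, each at a uniform half-edge of the current graph. The first $\ell_2$ leaves represent fixed points of $a$, and the others fixed points of $b$.*

*Proof.* Each subgroup comes from $(N-1)!$ connected labeled graphs, so we may take a uniform such graph and number its leaves at random within each type. The graph has cycle rank $n/6+1\ge2$. Hence the neighbor of the last leaf is a triangle without a loop. Delete both, join the two freed half-edges, and normalize the labels. To reverse this operation, one chooses a half-edge of the smaller graph and the labels of the deleted cosets. The number of choices of each kind does not depend on the smaller graph. So that graph is uniform and, given it, so is the half-edge. We conclude by induction. ∎

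Asymptotic statements on random quantities are understood in probability.

## 3 Test functions on a random silhouette

In this section and in Section 5, $n$ is a multiple of 6, $b$ is given on $[n]$ without fixed points, and $a$ is a uniform perfect matching. Let $X$ be the resulting surface. Fix $M\ge1$ and set
$$L=Mn^{1/4},\qquad S=3L,\qquad Y=Mn^{1/2}.$$
Constants $C$ may depend on $M$.

### 3.1 Walks

A *word* is a non-empty product $\gamma$ of the letters $ba$ and $b^{-1}a$. Its *runs* are its maximal blocks of equal letters. If they have lengths $k_1,\dots,k_r$, let
$$j(\gamma)=k_r,\qquad w(\gamma)=1/K(k_1,\dots,k_r),$$
where $K$ is the denominator of the continued fraction $[0;k_1,\dots,k_r]$. Classically, $K$ is invariant under reversal and supermultiplicative under concatenation. It is at least $(\frac{1+\sqrt5}2)^{r-1}$, and $\sum_{k_1,\dots,k_r}K^{-2}\le2$ for each $r$.

All sums below are over words with at most $Y$ letters and at most $S$ runs. Thus
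$$\sum_\gamma w(\gamma)^2\le4S,\qquad\sum_\gamma j(\gamma)w(\gamma)^2\le CS\log n.\tag{2}$$

A *walk* $\omega$ consists of such a word, of length $m$ say, and of arbitrary half-edges $i_0,\dots,i_m$. It *starts* at $i_0$ and *ends* at $\omega^+=i_m$. If letter $t$ is $b^{\pm1}a$, step $t$ *leaves* by $i'=i_{t-1}b^{\pm1}$. It uses the corner $\{i_{t-1},i'\}$ and then the pair $\{i',i_t\}$. This pair is a *jump* if $t<m$ and letters $t$ and $t+1$ differ. Otherwise it is an *edge*. Set
$$Z_\omega=\prod_{\text{edges}}\mathbf 1[i'a=i_t]\ \prod_{\text{jumps}}\Big(\mathbf 1[i'a=i_t]-\frac1n\Big).$$
When a run crosses an edge, the corners it uses at the two ends determine each other, whatever the direction of travel. So each edge has two *sides*, and a run follows one of them.

A run is *good* if two conditions hold:

- its corners are distinct, and none is used by an earlier run;
- its last step leaves by a half-edge which belongs to no earlier jump.

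A walk is *admissible* if all its runs are good, except possibly the last one. From now on, all walks are admissible. Note that a walk never repeats a jump.

A walk is *good* if its last run is good, and *bad* otherwise. Let $\Lambda(\omega)=j(\gamma)$ in the first case and $\Lambda(\omega)=Y$ in the second, and write $w(\omega)=w(\gamma)$. We denote the Hilbert–Schmidt norm by $\|\cdot\|_2$.

**Proposition 3.1.** *Let $c(\omega,\omega',r)$, for $r\in\mathbb Z/3$, be deterministic numbers with $|c|\le\Lambda(\omega)w(\omega)w(\omega')$. Assume that, for good $\omega$, $c(\omega,\omega,0)=c(\gamma)$ depends only on the word. For $x,x'\in[n]$ let*
$$Q_{xx'}=\sum_{\omega\text{ from }x}\ \sum_{\omega'\text{ from }x'}\ \sum_rc(\omega,\omega',r)\,Z_\omega Z_{\omega'}\Big(\mathbf 1[\omega^+b^r=\omega'^+]-\frac1n\Big).$$
*Then*
$$\mathbb E\Big|\operatorname{tr}Q-n\sum_\gamma c(\gamma)\Big|\le n^{39/32+o(1)},\qquad\mathbb E\|Q\|_2^2\le n^{39/16+o(1)}.$$
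*Moreover, if the $f_\omega$ are deterministic vectors in a Hilbert space with $\|f_\omega\|\le w(\omega)$, then*
$$\mathbb E\sum_i\Big(\sum_x\Big\|\sum_{\omega\text{ from }x\text{ to }i}Z_\omega f_\omega\Big\|^2\Big)^2\le n^{15/8+o(1)}.$$

### 3.2 A test function on the hyperbolic plane

The Farey triangles below $e$ are $T$ and the $\gamma T$, and one enters $\gamma T$ through $\gamma e$. For each side $\sigma$ of $T$, fix a locally Lipschitz function $\Theta_\sigma:T\to[0,1]$ with $|\nabla\Theta_\sigma|\le Ch$, equal to 1 on $\sigma$ and to 0 on the other sides. We take it to vanish above height 2 in the cusp opposite to $\sigma$. Let $\Theta_\gamma$ be the corresponding function on $\gamma T$, for the side through which one leaves when starting a new run.

With $w=w(\gamma)$ and $j=j(\gamma)$, we have, for an absolute constant,
$$y^{1/2}\le Cw\,\frac{j\sqrt h}{j+h}\ \text{ on }\gamma T,\qquad y^{1/2}\le\frac{Cw}{\sqrt h}\ \text{ on }\operatorname{supp}\Theta_\gamma.\tag{3}$$
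Indeed, the ends of $\gamma e$ have denominators $q\le q'$ with $1/w\le q'\le(j+1)q$. The last run turns around the first of these ends. Where the height is attained at that vertex, $y\le h/(q'^2+q^2h^2)$. Where it is attained at another vertex, $y\le1/(q'^2h)$.

Define a continuous function $\delta$ below $e$ by $\delta(\gamma z)=|\gamma|+1-\Theta_e(z)+h(z)$ for $z\in T$, where $\gamma$ may be empty. Let $\Psi=\max(0,1-\delta/Y)$ below $e$, and $\Psi=0$ elsewhere. Then $|\nabla\Psi|\le Ch/Y$ below $e$. Fix $\phi\in C_c^\infty(1,2)$ with $\int\phi^2=1$, and set
$$F_1=y^{1/2}\,\phi\big(L^{-1}\log(1/y)\big),\qquad F=F_1\Psi.$$

On the support of $F_1$, the condition $\Psi\ne0$ forces $h<Y$ and $|\gamma|<Y$. It excludes $T$, on which $y\ge1/(Ch)$. By (3) it gives $e^{-L}\le Cw\sqrt Y$, so $\gamma$ has at most $S$ runs. Hence, for large $n$, $F$ is Lipschitz, compactly supported, and carried by the words of Section 3.1.

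**Lemma 3.2.** *There is an absolute constant $C_0$ such that*
$$\mathcal E(F)\le\frac{C_0L}{M\sqrt n},\qquad\int F^2\sim L,\qquad\int\big||\nabla F|^2-\tfrac14F^2\big|=o(L).$$
*For $f\in C_c^\infty(\mathbb H)$, we have $\ L^{-1}\sum_{g\in\mathsf G}\langle F\circ g,f\rangle^2\to\frac3\pi\int\langle v_\xi,f\rangle^2d\xi$.*

*Proof.* Let $\gamma'$ be $\gamma$ without its last run, so that $jw(\gamma)\le w(\gamma')$, with $w=1$ for the empty word. By (1), (3) and (2), with absolute constants,
$$\mathcal E(F)\le\frac CL+\frac C{Y^2}\sum_\gamma w(\gamma')^2\int_0^Y\frac{h\,dh}{(j+h)^2}\le\frac CL+\frac{CS}{Y^2}\sum_{j\le Y}\log\frac{2Y}j\le\frac CL+\frac{CS}Y.$$

Let $F_2$ be the restriction of $F_1$ to the strip $0\le x\le1$, so that $\int F_2^2=L$. Outside a set of $x$ of measure $O(Sn^{-1/3}\log n)=o(1)$, the first $S+2$ partial quotients of $x$ have sum at most $n^{1/3}$. For these $x$, we have $\delta=O(n^{1/3})$ on the segment $e^{-2L}\le y\le e^{-L}$. So $\int(F-F_2)^2=o(L)$, which gives the second claim. The third follows from (1) and the Cauchy–Schwarz inequality, since $|\nabla y^{1/2}|=\frac12y^{1/2}$.

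The map $F\mapsto(\langle F\circ g,f\rangle)_g$ is bounded from $L^2$ to $\ell^2$, so we may use $F_2$ in the last claim. The height is bounded on the translates of $\operatorname{supp}f$, so they do not meet the sides of the strip where $F_1\neq0$. The sum is therefore a sum over coprime bottom rows $\pm(c,d)$. We have $(\mathrm{Im}\,gz)^{1/2}=v_{-d/c}(z)/R$, where $R^2=c^2+d^2$ and the base point is $\sqrt{-1}$. Coprime pairs have density $6/\pi^2$ in every sector. Up to $o(L)$, the sum is
$$\frac12\cdot\frac6{\pi^2}\cdot2\pi\int\phi\Big(\frac{2\log R}L\Big)^2\frac{dR}R\ \int\langle v_\xi,f\rangle^2d\xi=\frac{3L}\pi\int\langle v_\xi,f\rangle^2d\xi.\qquad∎$$

### 3.3 Transfer to the silhouette

**Proposition 3.3.** *There are compactly supported Lipschitz functions $u_x$ on $X$, for $x\in[n]$, with the following properties. Write $\mathbb A(q)=\frac1{nL}\sum_{x,i}q(u_x^i)$.*

1. *We have $\sum_x\int u_x^2\sim nL$ and $\sum_x\mathcal E(u_x)\le(C_0/M+o(1))L\sqrt n$.*
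2. *If $\mathcal E_{T'}$ is the energy on a fixed measurable set $T'\subset T$, then $\mathbb A(\mathcal E_{T'})\to0$.*
3. *If $D\subset\mathbb H$ is a disc and $\lambda$ is a continuous linear form on $H^1(D)$, then $\mathbb A(\lambda^2)\to\frac3\pi\int\lambda(v_\xi)^2d\xi$.*
4. *The Gram matrix of the $u_x$ satisfies $\|\cdot\|_2^2\le n^{23/16+o(1)}$ for $\mathcal E$, and $\|\cdot\|_2^2\le n^{39/16+o(1)}$ for the $L^2$ and $H^1$ products.*
5. *We have $\sum_i\big(\sum_x\|u_x^i\|^2_{H^1(T)}\big)^2\le n^{15/8+o(1)}$.*

*Proof.* Fix $x$. Let $U(\gamma)_i=\sum Z_\omega(\mathbf 1[\omega^+=i]-\frac1n)$, summed over the walks from $x$ with word $\gamma$. Let $U'(\gamma)_i$ be the same sum over bad walks only. Turning the last edge into a jump projects onto vectors with sum zero, which does not change these centered vectors. So, for a letter $t$,
$$U(\gamma t)_{it}=\begin{cases}U(\gamma)_i&\text{if }\gamma\text{ ends with }t,\\U(\gamma)_i-U'(\gamma)_i&\text{otherwise.}\end{cases}$$
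For $k\in[n]$, the function $V_k$ equal to $U(\gamma)_{k\gamma}-\Theta_\gamma U'(\gamma)_{k\gamma}$ on $\gamma T$ is therefore continuous across sides. We set
$$u_x=\sum_k(\iota_k)_*(FV_k),$$
where $(\iota_k)_*$ denotes summation over fibers.

Let $\Psi_\omega$ be the function on $\gamma T$ equal to $\Psi$ if $\omega$ is good, and to $\Psi(1-\Theta_\gamma)$ if it is bad. Let $f_\omega=(F_1\Psi_\omega)\circ\gamma$. Then, on $T$,
$$u_x^i=\sum_{\omega\text{ from }x}\sum_rZ_\omega\Big(\mathbf 1[\omega^+=ib^r]-\frac1n\Big)f_\omega\circ b^{-r}.\tag{4}$$
By (3), $|f_\omega|+|\nabla f_\omega|\le Cw(\omega)\sqrt h\,\mathbf 1[h\le Y]$. Hence $\|f_\omega\|^2_{H^1(T)}\le Cw(\omega)^2\log n$.

Let $q$ be a bounded symmetric bilinear form on $H^1(T)$. By (4), the matrix $\sum_iq(u_x^i,u_{x'}^i)$ is of the form considered in Proposition 3.1, up to a factor $C\log n$. Since $nL\ge n^{5/4}$, we get
$$\mathbb A(q)=L^{-1}\sum_{g\in\mathsf G}q(F\circ g)+o(1).\tag{5}$$
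With Lemma 3.2, this proves the first half of item 1, item 2, and the boundedness of $\mathbb A(\|\cdot\|^2_{H^1(T)})$. Proposition 3.1 also gives item 4 for $L^2$ and $H^1$. It gives item 5 as well, since the terms $\frac1n$ in (4) produce an average over $i$, which is handled by convexity.

The energy requires more precision. Integration by parts gives
$$\mathcal E(F_1W,g)=\int Wg\,(\Delta-\tfrac14)F_1+\nabla W\cdot(F_1\nabla g-g\nabla F_1),$$
and $|(\Delta-\frac14)F_1|\le CL^{-2}y^{1/2}$. For a function $g$ on $T$, let $B_\omega(g)$ be this integral taken over $\gamma T$, for $W=\Psi_\omega$ and the function $g\circ\gamma^{-1}$. Applying the identity to $W=\Psi V_k$, we find, for Lipschitz $v$ on $X$,
$$\mathcal E(u_x,v)=\sum_{\omega\text{ from }x}\sum_iZ_\omega\Big(\mathbf 1[\omega^+=i]-\frac1n\Big)B_\omega(v^i).\tag{6}$$
Suppose that $|g|+|\nabla g|\le\sqrt h$. For good $\omega$, (3) gives
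$$|B_\omega(g)|\le Cw\int_{1/2}^Y\Big(\frac1{L^2}+\frac hY\Big)\frac j{j+h}\,\frac{dh}h.$$
For bad $\omega$, the gradient of $\Theta_\gamma$ adds at most $Cw\int_{1/2}^Ydh/h$. In both cases
$$|B_\omega(g)|\le Cn^{-1/2}(\log n)\,\Lambda(\omega)w(\omega).\tag{7}$$
So Proposition 3.1 applies to the matrix $\mathcal E(u_x,u_{x'})$, with $c=B_\omega(f_{\omega'}\circ b^{-r})$ and a factor $n^{-1/2+o(1)}$. Here $\sum_\gamma c(\gamma)=\mathcal E(F)$. Thus $\sum_x\mathcal E(u_x)=n\mathcal E(F)+O(n^{23/32+o(1)})$. Since $L\sqrt n\ge n^{3/4}$, this completes items 1 and 4.

For item 3, we may assume that $D$ meets the interior of $T$. Both sides are $O(\|\lambda\|^2)$, so it suffices to treat a dense set of forms. We take $\lambda=\langle\cdot\,,f_0+(\Delta-\frac14)f\rangle$, with $f_0$ and $f$ smooth and compactly supported in the interiors of $D\cap T$ and $D$ respectively. These forms are dense: a function which they all annihilate is an eigenfunction vanishing on an open set, and hence is zero.

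For $f=0$, the claim follows from (5) and Lemma 3.2. By the Cauchy–Schwarz inequality, it remains to show that $\mathbb A(\lambda^2)\to0$ when $f_0=0$. By (6), $\lambda(u_x^i)=\mathcal E(u_x,(\iota_i)_*f)$ is a sum, over a fixed finite set of $g\in\mathsf G$, of the terms
$$\sum_{\omega\text{ from }x}Z_\omega\Big(\mathbf 1[\omega^+=ig]-\frac1n\Big)B_\omega(f\circ g).$$
For each $g$, the sum of their squares over $x$ and $i$ is a trace as in Proposition 3.1, with $c=\mathbf 1[r=0]B_\omega(f\circ g)B_{\omega'}(f\circ g)$. By (7) and (2), it is at most $n^{-1/2+o(1)}nS=o(nL)$. ∎

## 4 Exceptional eigenvalues of generic subgroups

We now lift the functions $u_x$ from the silhouette to $X_H$.

### 4.1 The effect of an insertion

Consider an edge of the silhouette, containing the half-edge $i$, on which insertions were made. It has become a path of triangles, each carrying a leaf or a tree. Each triangle $P$ of this path has a reflection exchanging its two sides along the path.

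We extend a function $u$ on $X$ as follows. Identify $P$ with $T$, preserving orientation, so that the side facing away from $i$ is $e$. Put $u^i$ on the half of $P$ containing that side, and extend it to $P$ by the reflection. This is continuous along the path. It is also symmetric on the third side of $P$, which may therefore be folded.

If something is attached to the third side, cut it along its axes of symmetry into chambers, which are fundamental domains of $\mathrm{PGL}_2(\mathbb Z)$. On each of them, copy the function from a chamber of $P$ adjacent to that side.

The resulting extension $\hat u$ is Lipschitz. Each insertion adds at most $C\|u^i\|^2_{H^1(T)}$ to its squared $H^1$ norm.

Apply this to $\mathbb H$, inserting a single folded triangle $P$ along $e$. We get a surface $\mathcal C$ made of two half-planes $\mathbb H_\pm$ and of $P$. It is the quotient of the Poincaré disc by $z\mapsto-z$, and $P$ is the quotient of a regular ideal square. On $P$, the function $\hat u$ consists of two copies of $u|_{T'}$, for a certain half $T'$ of $T$.

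**Lemma 4.1.** *Let $\epsilon>0$. There are compactly supported Lipschitz functions $\beta_1,\dots,\beta_m$ on $\mathcal C$, orthonormal for $\mathcal E$, such that the linear forms $\lambda_s(u)=\mathcal E(\hat u,\beta_s)$ satisfy*
$$\int\sum_s\lambda_s(v_\xi)^2\,d\xi\ge1-\epsilon.$$

*Proof.* By (1), $\mathcal E$ is positive definite on compactly supported functions on $\mathcal C$. Take a countable family which is $H^1$-dense among the Lipschitz functions supported in each ball of integer radius about the cone point. Orthonormalize it into $(\beta_s)_{s\ge1}$. Then
$$\sum_{s\ge1}\lambda_s(v)^2\ge\sup_\beta\ \mathcal E(\hat v,\beta)^2/\mathcal E(\beta).$$

Let $\xi$ be interior to the ideal boundary of $\mathbb H_-$. Lift $\mathbb H_-$ to the disc, and take the center as base point for $v=v_\xi$. These $\xi$ then form a set of measure $\frac14$. We show that the supremum is at least 2. The same argument applies to $\mathbb H_+$, so the lemma follows by monotone convergence.

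The function $\tilde v=v_\xi+v_{-\xi}$ on the disc descends to an eigenfunction on $\mathcal C$. Let $\beta=\tilde v-\hat v$. Consider the four pieces formed by $\mathbb H_\pm$ and the two halves of $P$. On each, $\beta$ is a combination of functions $v_\eta$ with poles outside the closure of the piece. So $\beta=O(e^{-\rho/2})$, where $\rho$ is the distance to the cone point.

Let $\mu$ be the sum, over the pieces, of the outward normal derivative of $\hat v$ times boundary length. Its density is also $O(e^{-\rho/2})$. For compactly supported $g$, we have $\mathcal E(\hat v,g)=\int g\,d\mu=-\mathcal E(\beta,g)$. Let $\psi$ be a cutoff going linearly from 1 at $\rho=R$ to 0 at $\rho=2R$. Then $\int\beta^2|\nabla\psi|^2=O(1/R)$. As $R\to\infty$,
$$\mathcal E(\hat v,\psi\beta)\to\int\beta\,d\mu,\qquad\mathcal E(\psi\beta)=\mathcal E(\beta,\psi^2\beta)+\int\beta^2|\nabla\psi|^2\to-\int\beta\,d\mu.$$
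It remains to see that $\int\beta\,d\mu=-2$.

First, $\int\hat v\,d\mu=0$. Indeed, the contributions of $\mathbb H_\pm$ cancel, and each half of $P$ contributes $\mathcal E_{T'}(v)=0$.

Next, as $\tilde v$ is smooth, $\int\tilde v\,d\mu$ is the sum over the pieces of the outward flux of $\tilde v\nabla\hat v-\hat v\nabla\tilde v$. For two poles $\infty$ and $0$ in the upper half-plane, the flux form of $v_0\nabla v_\infty-v_\infty\nabla v_0$ is $\sin\theta\,d\theta$, with $\theta=\arg z$. So the flux out of a piece is 0 if its closure contains neither pole. It is $-2$ for a half-plane containing only $\infty$. The only non-zero term therefore comes from the poles $\xi$ and $-\xi$ on $\mathbb H_-$, and it equals $-2$. ∎

Replacing $u$ by $\hat u-\sum_s\lambda_s(u)\beta_s$ changes the energy by
$$q(u)=2\mathcal E_{T'}(u)-\sum_s\lambda_s(u)^2.$$
The $\lambda_s$ are continuous on $H^1(D)$ for a large disc $D$. By Proposition 3.3,
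$$\mathbb A(q)\le-\tfrac3\pi(1-\epsilon)+o(1).\tag{8}$$

### 4.2 Proof of Theorem 1.1

Choose $\epsilon$ and $M$ so that $\eta=\frac3\pi(1-\epsilon)-c-C_0/M>0$. Let $B$ be a finite connected union of Farey triangles containing $T$, $aT$ and $D$, and such that the $\beta_s$ are supported in $B\cup P$.

We condition on $\ell_2\sim N^{1/2}$ and $\ell_3\sim N^{1/3}$, so that $n\sim N$, and we apply Lemma 2.1. A random matching gives a connected graph with probability tending to 1. So Proposition 3.3 holds for the silhouette.

Let $\ell=\ell_2+\ell_3$. The $k$-th insertion is made at one of $n+4(k-1)$ half-edges. We can therefore find independent uniform $i_1,\dots,i_\ell\in[n]$, independent of the silhouette, such that it is made at $i_k$ with probability $1-O(k/n)$. Every modified edge of the silhouette contains some $i_k$. Call $k$ *regular* if the following hold:

- the $k$-th insertion is made at $i_k$, and it is the only one over that edge;
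- $\iota_{i_k}$ embeds $B$;
- $\iota_{i_k}(B)$ meets no other $\iota_{i_{k'}}(B)$.

Since $\ell^2=O(n)$ and short cycles are few, there are $O(1)$ irregular indices.

Extend each $u_x$ to $X_H$ as in Section 4.1. For each regular $k\le\ell_2$, subtract $\sum_s\lambda_s(u_x^{i_k})\beta_s$ around the new cone point. Call the result $\bar u_x$.

Let $G_i$ be the Gram matrix of the $u_x^i$ in $H^1(B)$, and let $g_i=\operatorname{tr}G_i$. By Proposition 3.3, $\sum_ig_i=O(nL)$ and $\sum_ig_i^2\le n^{15/8+o(1)}$. Averaging over the $i_k$, we get
$$\sum_kg_{i_k}=O(L\sqrt n),\qquad\sum_{k>\ell_2}g_{i_k}=O(Ln^{1/3}),\qquad\max_kg_{i_k}\le n^{11/16+o(1)}.$$
Hence $\sum_x\int\bar u_x^2\sim nL$, and
$$\sum_x\mathcal E(\bar u_x)=\sum_x\mathcal E(u_x)+\sum_{k\le\ell_2}\sum_xq(u_x^{i_k})+o(n^{3/4}).$$
Given the silhouette, the middle sum has mean $\ell_2L\,\mathbb A(q)$. Its variance is at most $C\frac\ell n\sum_ig_i^2=o(n^{3/2})$.

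Let $\bar Q$ be the Gram matrix of the $\bar u_x$ for the form $\mathcal E+cN^{-1/2}\langle\cdot,\cdot\rangle$. By (8) and item 1 of Proposition 3.3,
$$\operatorname{tr}\bar Q\le-(\eta-o(1))\,Mn^{3/4}.$$

The difference between $\bar Q$ and the corresponding matrix for the $u_x$ lies between $\pm O(1)\sum_kG_{i_k}$, in the sense of quadratic forms. Its Hilbert–Schmidt norm is therefore $O(\|\sum_kG_{i_k}\|_2)$, as one sees in a basis of its eigenvectors. Given the silhouette,
$$\mathbb E\Big\|\sum_kG_{i_k}\Big\|_2^2\le\frac{\ell^2}{n^2}\Big\|\sum_iG_i\Big\|_2^2+\frac\ell n\sum_ig_i^2,$$
and $\sum_iG_i$ is a constant multiple of the $H^1$ Gram matrix. By items 4 and 5, $\|\bar Q\|_2^2\le n^{23/16+o(1)}$.

By the Cauchy–Schwarz inequality, $\bar Q$ has at least $(\operatorname{tr}\bar Q)^2/\|\bar Q\|_2^2\ge n^{1/16-o(1)}$ negative eigenvalues. By the min-max principle, $X_H$ has at least as many eigenvalues below $\frac14-cN^{-1/2}$. Only one of them is 0. ∎

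## 5 Proof of Proposition 3.1

### 5.1 Systems of four walks

A *system* is a quadruple of walks $(\omega_1,\omega_1',\omega_2,\omega_2')$ of one of the following types.

- **(A)** For each $k$, the walks $\omega_k$ and $\omega_k'$ have the same start and end in the same triangle, and they are not one and the same good walk.
- **(B)** The walks $\omega_1,\omega_2$ have the same start, and so do $\omega_1',\omega_2'$. For each $k$, the walks $\omega_k$ and $\omega_k'$ end in the same triangle.
- **(C)** The starts are as in (A), and all four walks have the same end.
- **(D)** The starts are as in (A) or (B), and the ends are free.

The *mass* of a system is $\Lambda(\omega_1)\Lambda(\omega_2)\,|\mathbb E\prod Z_\omega|\prod w(\omega)$, with products over the four walks. In type (C), we omit the factors $\Lambda$.

**Lemma 5.1.** *The total mass of the systems of type (A), (B), (C), (D) is at most $n^{s/16+o(1)}$, with $s=39,39,30,68$ respectively.*

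*Proof of Proposition 3.1.* Split $Q$ according to the two terms $\mathbf 1[\cdot]$ and $\frac1n$, and expand the squares. Type (D) bounds the contributions of the second term by $n^{68/16-2+o(1)}$. Types (B) and (C) then give the last two claims.

Type (A) bounds the second moment of the rest of the trace, except for the sum $\sum_\gamma c(\gamma)W_\gamma$. Here $W_\gamma$ is the sum of $Z_\omega^2$ over all good walks with word $\gamma$. Since $\sum_k(\mathbf 1[ia=k]-\frac1n)^2\le1$, we have $W_\gamma\le n$. By (2), it now suffices to prove that $\mathbb EW_\gamma\ge n-CSY$. For this, we show that the true trajectory of a given half-edge under $\gamma$ is a good walk with probability $1-O(SY/n)$.

Reveal $a$ along this trajectory, which visits triangles $z_0,\dots,z_m$. A time is *critical* if it is within 3 of $0$, of $m$, or of a jump. A *return* is a step $t$ which reveals a new pair and has $z_t=z_s$ for some $s<t$. It is *dangerous* if $s$ or $t$ is critical, if $t-s\le3$, or if one of $z_{s-1},z_s,z_{s+1}$ has already been visited twice.

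After any other return, the trajectory uses a new corner of $z_s$. It then follows the unused side of an old edge to $z_{s\pm1}$. There it uses a new corner and leaves by an unrevealed half-edge. So, if there is no dangerous return, no corner is repeated and the triangles adjacent to a jump or to the last step are visited once. All runs are then good.

A new pair leads to a given triangle with probability $O(1/n)$. The expected number of returns is thus $O(Y^2/n)=O(1)$, and a dangerous one occurs with probability $O(SY/n)$. ∎

### 5.2 From systems to schemes

We now prove Lemma 5.1. Let $R$ be the set of edges of the four walks. We may assume that it is a partial matching, since otherwise the mass is 0. A jump which is not in $R$ is a *link*, and its *multiplicity* is the number of times it is used. A link has two ends, called *ports*, which may lie on the same half-edge. A port is *simple* if its link has multiplicity 1, and its half-edge carries no other port and no edge of $R$. A link is *lonely* if both its ports are simple.

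**Expectation.** Let $l$ be the number of links, of which $s$ are lonely and $s'$ have multiplicity 1 without being lonely. We claim that
$$\Big|\mathbb E\prod Z_\omega\Big|\le C\,n^{-|R|-l}\,2^{s'}n^{-s/3}.\tag{9}$$
This is a variant of an estimate in [6].

Let $\Xi_k$ be a chi-square variable with $n+1-2k$ degrees of freedom. A given matching with $k\le4Y$ pairs lies in $a$ with probability
$$\pi_k=\prod_{t=1}^k(n+1-2t)^{-1}=\mathbb E\,\Xi_0^{-k}\le Cn^{-k}.$$
Take $k$ indicators and $s$ centered indicators of disjoint pairs. The expectation of their product is
$$\mathbb E\big[\Xi_0^{-k}(\Xi_0^{-1}-n^{-1})^s\big]=\pi_{k+s}\,\mathbb E(1-\Xi_{k+s}/n)^s.$$
Since $s\le4S$, the $L^s$ norm of $1-\Xi_{k+s}/n$ is $O(Y/n+\sqrt{S/n})$, which is less than $n^{-1/3}$.

For a non-lonely link of multiplicity $m$, write $(\mathbf 1-\frac1n)^m=\alpha\mathbf 1+(-\frac1n)^m$, where $\mathbf 1$ is its indicator and $|\alpha|\le1$. Expanding these factors gives (9).

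**Diagrams.** The *diagram* of a system is the graph formed by the visited triangles, $R$ and the links, together with the four walks. We forget the labels of the half-edges but keep their cyclic orders. A diagram with $v$ vertices comes from at most $n^v$ systems. With (9), this gives a factor $n^\chi$, where $\chi$ is the Euler characteristic of the diagram. The triangles containing a start or an end are *marked*.

A *crossing* is an edge of $R$ joining two distinct unmarked triangles which meet no jump, and in each of which the used corners are exactly the two adjacent to that edge. Distinct crossings are disjoint. We *undo* a crossing by doubling the edge and its two triangles, with one copy for each side. This raises $\chi$ by 1 and creates no crossing. It preserves the words, the jumps, the simple ports, goodness, and equality of walks.

A diagram without crossings comes from at most $(CY^2)^t/t!$ diagrams with $t$ crossings. Since $\sum_t(CY^2/n)^t/t!$ is bounded, we may assume that there is no crossing.

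**Schemes.** Consider the components of the graph $R$ on the vertices of the diagram. A component is *plain* if it is a tree with two ports and no marked vertex. It is then a path, which walks cross from port to port. Each of its edges lies inside a run, so every walk crosses it in a single run. A *chain* is a maximal sequence of links joined by plain components. All links of a chain have the same multiplicity.

Let $R'$ be the union of the other components. A *node* is a vertex of $R'$ which is marked, meets a jump, or has degree 3 in $R$. The nodes cut $R'$ into paths, called *arcs*, and every run in $R'$ is a union of arcs or a single node. Let $V\le4Y+4$ be the number of nodes, and set $\bar n=n/V\ge\sqrt n/C$.

The *scheme* is the graph formed by the nodes, arcs and chains, with the routes of the walks. It records the directions of turning, and which arcs have length 1. It forgets the other lengths, and the number of plain components in each chain. If a last run goes around a closed circuit, it also forgets the number of complete rounds.

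A corner is used by at most two runs of each walk, so schemes have bounded degree. Before its last run, a walk is described by a bounded amount of data at each node, and the last run is determined by its two extremities. A scheme has at most two components, so its cycle rank is at most $2-\chi$. Choose a spanning forest and then pair the remaining ends. This shows that there are at most $C^VV^{2-\chi}$ schemes with given $V$ and $\chi$. The sum over schemes therefore turns $n^\chi$ into at most $C^V\bar n^{\chi}$, where
$$\chi=\chi(R')-\#\text{chains}.$$

**Summing over chains.** Give a port of $R'$ the cost $\vartheta=10$ if it is simple, and $\vartheta=6$ otherwise. By supermultiplicativity, each traversal of a chain has weight at most $1/K(k_1,\dots,k_r)$, where the $k_t$ are the sizes of its plain components. Each run in $R'$ has weight at most the inverse of its length.

Suppose that there are $f$ chains of multiplicity at least 2. For each of them, the sum of the weights for fixed $r$ is at most 2. The numbers $r$ add up to at most $4S$. With $\sigma=\bar n^{1/4}$, they can be chosen in at most $e^{4S/\sigma}(\sum_re^{-r/\sigma})^f\le C^V\sigma^f$ ways. Including its factor $\bar n^{-1}$, each such chain contributes $\bar n^{-12/16}$.

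In a chain of multiplicity 1, the sum of the weights for fixed $r$ is at most $(\log n)^r$, and the inner links are lonely. By (9), the chain contributes $O(\bar n^{-1}\log n)$. If both its end ports are simple, all its links are lonely, and it contributes $O(\bar n^{-4/3})$.

Altogether, the chains contribute at most $(\log n)^{CV}\bar n^{-\sum\vartheta/16}$.

**Summing over arcs.** Let $l_\alpha$ be the length of the arc $\alpha$, and let $\bar l_\alpha=\min(l_\alpha,\bar n^{1/2})$. Since $\sum l_\alpha\le4Y$, we have $\prod(l_\alpha/\bar l_\alpha)\le\exp(4Y\bar n^{-1/2})\le C^V$.

For a run $\rho$ in $R'$, let $\bar l(\rho)$ be the largest $\bar l_\alpha$ along it, or 1 if it contains no arc. Its weight is at most $1/\bar l(\rho)$. Summing over the number of rounds of a last run costs a factor $O(\log n)$. Moreover, $\Lambda\le CV\bar l(\rho)$ for a good walk with last run $\rho$, and $\Lambda\le CV\bar n^{1/2}$ for a bad walk.

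The sum of $\prod l_\alpha^{-1}$ over all lengths is at most $(\log n)^{CV}$. So it remains to bound the maximum of $\Lambda(\omega_1)\Lambda(\omega_2)\prod\bar l_\alpha/\prod\bar l(\rho)$.

Let $A$ be a set of arcs of length at least 2. Call a run *long* if it contains an arc of $A$, and let $\nu$ be the number of long runs. Let $\varepsilon_k=1$ if $\omega_k$ is bad or has a long last run, and $\varepsilon_k=0$ otherwise. In type (C), let $\varepsilon_k=0$.

Write $\log\bar l=\int_1^{\sqrt{\bar n}}\mathbf 1[\bar l>t]\,dt/t$, and take $A=\{\alpha:\bar l_\alpha>t\}$ at level $t$. This bounds the maximum by $CV^2\max_A\bar n^{(|A|-\nu+\varepsilon_1+\varepsilon_2)/2}$.

The schemes with $V$ nodes therefore have total mass at most $(\log n)^{CV}\bar n^{E/16}$, where $E$ is the maximum over these schemes and over $A$ of
$$E(A)=16\chi(R')+8(|A|-\nu+\varepsilon_1+\varepsilon_2)-\sum\vartheta.$$

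**Lemma 5.2.** *We have $E(A)\le s$, with $s$ as in Lemma 5.1, and $E(A)\le C-V/C$.*

The second bound makes the sum over large $V$ negligible, and the first handles bounded $V$. So Lemma 5.2 implies Lemma 5.1.

### 5.3 Proof of Lemma 5.2

Remove from $R'$ the interiors of the arcs of $A$, and call the components *junctions*. For a junction $J$, let

- $p$ be the number of ends of arcs of $A$ at $J$;
- $d$ be the number of ports of $J$;
- $\tau$ be the number of extremities of long runs in $J$;
- $\tau^*$ be the number of walks whose last long run terminates in $J$.

These $p$ arc ends and $d$ ports are the *exits* of $J$. A *pass* is a maximal portion of a walk inside $J$. Walks do not backtrack, so a pass through a tree cannot enter and leave by the same exit. Set
$$x(J)=16\chi(J)-4p-3\tau-2\tau^*-\sum_{\text{ports of }J}\vartheta.$$
Summing over junctions, we have $\sum p=2|A|$ and $\sum\tau=2\nu$. With $\nu^*=\sum\tau^*\le\min(\nu,4)$, we get
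$$E(A)=\sum_Jx(J)+8(\varepsilon_1+\varepsilon_2)-2(\nu-\nu^*).\tag{10}$$

**Claim 5.3.** *If $J$ has no marked vertex, then $x(J)\le0$. Equality implies that $J$ is a tree with $p=d=1$, $\tau=2$ and $\tau^*=0$.*

*Proof.* The junction has an exit, so $x(J)<0$ unless it is a tree. Assume that it is a tree. Then $p+d\ge2$.

If $p=0$, then $d\ge3$ because $J$ is not plain. So $x(J)\le-2$.

If $p\ge1$ and $d\ge2$, then either $p\ge2$ or $\tau\ge1$. So $x(J)\le-3$.

If $d=1$, let $m$ be the multiplicity of the port. Every pass through the port also uses an arc of $A$, so $\tau\ge m$. For $p\ge2$, this gives $x(J)\le-1$. For $p=1$, the junction is a path and $\tau=m$. If $m=1$, the port is simple and $x(J)\le-1$. Otherwise $x(J)=6-3m-2\tau^*\le0$.

Let now $d=0$, so that $\tau$ is even. If $\tau>0$, there is a jump in $J$. As with plain components, this excludes $p=2$, and so $x(J)\le-2$.

If $d=\tau=0$, no jump meets $J$. Its nodes are then its $p-2\ge1$ trivalent vertices. Each of them has two used corners, hence an edge followed on both sides, whose other endpoint is also trivalent. So $p=3$ is impossible, and $p=4$ would give a crossing. Thus $p\ge5$ and $x(J)\le-4$. ∎

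We now assign *credits*. Each of the two starts has credit 10. In types (A) and (B), the common end of $\omega_k$ and $\omega_k'$ has credit $10-8\varepsilon_k$. In type (C), the single end has credit 10. In type (D), each of the four ends has credit 8. The credit of a junction is the sum of the credits it contains.

**Claim 5.4.** *If $J$ has a marked vertex, then $x(J)$ is at most its credit.*

*Proof.* Suppose that $J$ has no exit. It then contains a start and an end, and no long run. If it is not a tree, $x(J)\le0$. If it is a tree, its walks are good, and its credit is at least 18. The inequality is strict in both cases.

Now let $J$ have an exit. We may assume that it is a tree. Since $p=1$ implies $\tau\ge1$, we have $x(J)\le10$, with equality only if the sole exit is a port. This settles the case of credit at least 10.

If the credit is 8, then $J$ contains the end of one walk and no start. With two exits or more, $x(J)\le8$. With one exit, there is only one pass. The exit is then an arc or a simple port, and $x(J)\le7$.

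In the remaining case, $J$ contains no start, and it contains the end of $\omega_k$ and $\omega'_k$ with $\varepsilon_k=1$. We show that $x(J)\le2$.

*(i) The last run of $\omega_k$ is long.* Then $p,\tau,\tau^*\ge1$. If $d\ge1$, this gives $x(J)\le1$. If $d=0$, then $\omega_k'$ also makes its last entry by an arc of $A$, so $\tau,\tau^*\ge2$. Hence $x(J)\le2$, with equality only if $p=1$ and $\tau^*=2$.

*(ii) The last run of $\omega_k$ is bad and not long.* It then lies in $J$ and visits some triangle for the second time. As $J$ is a tree, $\omega_k$ made an earlier pass through $J$. This walk repeats no link, and no arc of $A$, because these arcs contain a corner and are used only by its good runs. So $J$ has at least three exits. If $d\ge2$, then $x(J)\le0$. If $d=0$, then $\tau\ge1$ and $x(J)\le1$. If $d=1$, then $x(J)\le2$. In that case $\omega_k$ has a long run, since it uses an arc of $A$. ∎

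By (10) and the two claims, $E(A)$ is at most $40,40,30,68$ in the four types. As $E(A)$ is an integer, it remains to exclude the value 40 in types (A) and (B).

Suppose then that equality holds at every junction. A junction with $\tau^*>0$ is necessarily as in (i), and the two walks counted by its $\tau^*$ end there. This rules out equality in (ii), where the last long run of $\omega_k$ would have to terminate in such a junction.

So all junctions are trees. The unmarked ones have two exits. The marked ones have one exit, and contain a single start or a single end. The component of a start in the diagram is therefore a tree containing just one end. The two walks from that start reach that end, which is impossible in type (B). Being in a tree, they are equal and good, which is excluded in type (A). Hence $E(A)\le39$.

We finally prove the second bound. Count exits in the degrees of the vertices of $J$. Then $\sum(\deg-2)=p+d-2\chi(J)$, and only marked vertices have degree less than 2. An unmarked node of degree 2 without a port meets a jump which is also an edge of $R$. The other endpoint of that edge is marked or has degree at least 3.

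It follows that $J$ has at most $C(2-\chi(J)+p+d)\le C(17-x(J))$ nodes. At most six junctions are marked. By Claim 5.3, the others have $x(J)\le-1$, except for at most $\nu$ of them with $x(J)=0$. Together with (10), this gives $V\le C(C-E(A))$. This completes the proof of Lemma 5.2, and hence of Proposition 3.1. ∎
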